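\documentclass[11pt]{amsart}
\usepackage{amssymb}
\newtheorem{theorem}{Theorem}
\newtheorem{corollary}[theorem]{Corollary}
\newcommand{\one}{\mathbf 1}
\newcommand{\cS}{\mathcal S}
\newcommand{\cB}{\mathcal B}

\begin{document}

\title[The $L\log\log L$ threshold for the Hilbert transform]
{A one-page counterexample below $L\log\log L$ for the Hilbert transform, and its sharpness}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
Caldarelli, Lerner and Ombrosi proved that the Hilbert transform does not map $L^1(M_\Phi w)$ to $L^{1,\infty}(w)$, uniformly in $w$, when $\Phi(t)=o(t\log\log t)$. We give a one-page proof under a weaker hypothesis. The weight is the indicator of a set defined by digits, the test function takes the values $0,\pm1$, and the only tool is Chebyshev's inequality. In an independent last section we show that the estimate does hold at $t\log\log t$, so the example covers every Young function for which the estimate fails.
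\end{abstract}

\maketitle

\section{Introduction}

Let $Hf(x)=\mathrm{p.v.}\int f(y)(x-y)^{-1}dy$. A Young function is a convex increasing function $\Phi:[0,\infty)\to[0,\infty)$ with $\Phi(0)=0$. In particular, $\Phi(t)/t$ is nondecreasing. For a weight $w$ put
$$
M_\Phi w(x)=\sup_{R\ni x}\ \inf\Big\{\mu>0:\frac1{|R|}\int_R\Phi(w/\mu)\le1\Big\},
$$
where $R$ ranges over intervals. The choice $\Phi(t)=t$ gives the Hardy--Littlewood operator $M$. The problem is to decide for which $\Phi$ there is a constant $c$ such that
\begin{equation}\label{weak}
w\{|Hf|>\lambda\}\le\frac c\lambda\int|f|\,M_\Phi w
\qquad\text{for all $w$, $f$ and $\lambda>0$.}
\end{equation}
Throughout, $\Psi(t)=t\log\log(e^e+t)$.

\subsection*{Known results}
P\'erez \cite{P} proved \eqref{weak} for $\Phi(t)=t\log^\varepsilon(e+t)$, $\varepsilon>0$. Domingo-Salazar, Lacey and Rey \cite{DLR} proved it under a condition that allows $\Phi(t)\sim\Psi(t)(\log\log\log t)^{1+\varepsilon}$. Hyt\"onen and P\'erez \cite{HP} conjectured that it holds for $\Phi=\Psi$. This case is listed as open in the 2026 paper \cite{RR}.

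In the other direction, Reguera and Thiele \cite{RT}, following Reguera's dyadic example \cite{R}, disproved \eqref{weak} for $\Phi(t)=t$. Caldarelli, Lerner and Ombrosi \cite{CLO} disproved it whenever $\Phi(t)/\Psi(t)\to0$.

The proof in \cite{CLO} starts from the Reguera--Thiele weight and its lower bound for $|Hw|$, which needs a recursive choice of signs and a six-term splitting of the singular integral. It adds an estimate for $(M(w^r))^{1/r}$, a version of the extrapolation argument of \cite{CUP}, Lorentz space duality, and a comparison of $\Phi$ with $t^r$ as $r\to1$. The theorem can also be deduced from the sharp $A_1$ lower bound of Lerner, Nazarov and Ombrosi \cite{LNO}, which again uses extrapolation and duality, with a more elaborate weight. Recently Os\c{e}kowski gave a direct counterexample, for the same $\Phi$, to the related ``dual'' inequality $\|Hf/M_\Phi w\|_{L^{1,\infty}(w)}\le c\|f\|_1$. We know that work only through the account in \cite{RR}.

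\subsection*{What is new}
Our main purpose is a short direct proof of the following theorem. It contains the theorem of \cite{CLO}, with $\liminf$ in place of $\lim$ and with explicit $w$, $f$ and $\lambda$.

\begin{theorem}\label{A}
For every integer $N\ge150$ there are a finite union of intervals $E$ with $|E|>0$ and a step function $f$ with values in $\{0,\pm1\}$ such that, for $w=\one_E$ and every Young function $\Phi$,
\begin{align}
w\{Hf>\log N-5\}&\ge\tfrac34|E|,\label{large}\\
\int|f|\,M_\Phi w&\le14K|E|,\qquad K=\max\{1,\,3^{-N}\Phi(3^N)\}.\label{small}
\end{align}
Consequently, if $\liminf_{t\to\infty}\Phi(t)/\Psi(t)=0$, then \eqref{weak} fails for every $c$.
\end{theorem}

We keep two things from \cite{RT}: the geometry of finely subdivided middle thirds, and the covering argument in Step 3 below. The new point is to estimate $Hf$ rather than $Hw$, with $f$ made of mean-zero pairs placed in the gaps of $E$. Each pair has a \emph{positive} Hilbert transform on all of $E$, so there are no signs to choose and no tails to estimate. What remains is a sum of independent random variables. It concentrates near its mean, as in Feller's weak law for the St.~Petersburg game \cite{F}. This gives the level set directly, without extrapolation or duality. The Orlicz estimate takes one line because $w$ is an indicator.

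Section \ref{secA} is the whole proof of Theorem \ref{A}. Section \ref{secB} is a complement, not needed for that proof. It shows that the hypothesis cannot be weakened further.

\begin{theorem}\label{B}
Inequality \eqref{weak} holds for $\Phi=\Psi$.
\end{theorem}

\begin{corollary}\label{C}
A Young function $\Phi$ satisfies \eqref{weak} for some $c$ if and only if $\liminf_{t\to\infty}\Phi(t)/\Psi(t)>0$.
\end{corollary}

\section{Proof of Theorem \ref{A}}\label{secA}

Let $d_1(x),d_2(x),\dots$ be the digits of $x\in[0,1)$ in base $b=3N$. A \emph{$j$-cell} is an interval of length $b^{-j}$ obtained by fixing the first $j$ digits. Let
$$
E_j=\{x\in[0,1): N\le d_i(x)<2N\text{ for }1\le i\le j\}.
$$
This is a union of $j$-cells, and $|E_j|=3^{-j}$. Define
$$
E=E_{N+1},\qquad f=\sum_{j=1}^Nf_j,\qquad
f_j=\one_{E_{j-1}}\big(\one_{\{d_j=N-1\}}-\one_{\{d_j=0\}}\big).
$$
Since $f_j$ vanishes outside $E_{j-1}\setminus E_j$, the function $f$ takes only the values $0,\pm1$.

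\medskip\noindent\textbf{Step 1: a pointwise bound for $Hf$.}
Let $1\le j\le N$, and let $x\in E$ not be an endpoint of a cell. On each $(j-1)$-cell $I\subset E_{j-1}$ we have $f_j=\one_{I^+}-\one_{I^-}$, where $I^-$ is the first and $I^+$ the last $j$-cell in the left third of $I$. That third does not contain $x$, so $y\mapsto1/(x-y)$ is increasing on it. Hence
$$
\int_{I^+}\frac{dy}{x-y}-\int_{I^-}\frac{dy}{x-y}\ge0 .
$$
We may therefore discard every $I$ except the one containing $x$. For that one, put $m_j=d_j(x)-N+2$. Then $0<x-y\le m_jb^{-j}$ for $y\in I^+$, and $x-y\ge(N-1)b^{-j}$ for $y\in I^-$. Thus $Hf_j(x)\ge\frac1{m_j}-\frac1{N-1}$, and so
$$
Hf\ge X-2\quad\text{a.e. on }E,\qquad\text{where } X=\sum_{j=1}^N\frac1{m_j}.
$$

\noindent\textbf{Step 2: Chebyshev's inequality.}
For $x$ chosen uniformly from $E$, the variables $m_1,\dots,m_N$ are independent and uniform on $\{2,\dots,N+1\}$. Hence
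$$
\mathbb EX=\sum_{m=2}^{N+1}\frac1m\ge\log N-1,\qquad
\operatorname{Var}X\le\sum_{m=2}^{N+1}\frac1{m^2}\le1 .
$$
So $X>\log N-3$ with probability at least $3/4$. This proves \eqref{large}.

\medskip\noindent\textbf{Step 3: the maximal function.}
Suppose $f_j(x)\ne0$, and let $R\ni x$ be an interval that meets $E$. In each $j$-cell of $E_j$, the set $E$ lies in the middle third and has density $\delta=3^j|E|\ge3^{-N}$. Since $x\notin E_j$, it follows that $|R|\ge b^{-j}/3$ and
$$
|E\cap R|\le\delta\,(|R|+2b^{-j})\le7\delta|R| .
$$
We have $\Phi(s)\le Ks$ for $s\le3^N$. Taking $\mu=7K\delta$, we get
$$
\frac1{|R|}\int_R\Phi(w/\mu)\le7\delta\,\Phi(1/\mu)\le\frac{7\delta K}{\mu}=1 .
$$
Therefore $M_\Phi w(x)\le7K3^j|E|$. As $\int|f_j|=2\cdot3^{-j}/N$, summing over $1\le j\le N$ gives \eqref{small}.

\medskip\noindent\textbf{Conclusion.}
If \eqref{weak} holds, then \eqref{large} and \eqref{small} give $\log N-5\le19cK$. For large $t$ take $N=\lfloor\log_3t\rfloor$. Since $\Phi(t)/t$ is nondecreasing, we obtain
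$$
\log\log t-6\le19c\,\max\{1,\Phi(t)/t\}.
$$
Hence $\liminf_{t\to\infty}\Phi(t)/\Psi(t)\ge1/(19c)>0$. \qed

\section{Sharpness: proof of Theorem \ref{B}}\label{secB}

Write $\langle f\rangle_Q=|Q|^{-1}\int_Qf$, and let $C$ denote absolute constants. Call a subfamily $\cS$ of a dyadic grid \emph{sparse} if, for each $Q\in\cS$, the members of $\cS$ strictly contained in $Q$ cover at most half of $Q$. Put $A_\cS f=\sum_{Q\in\cS}\langle f\rangle_Q\one_Q$. We use two standard results.
\begin{itemize}
\item The Fefferman--Stein inequality \cite{FS}: $\lambda\,w\{Mf>\lambda\}\le C\int|f|\,Mw$.
\item Sparse domination \cite{L,LN}: for each compactly supported $f\in L^1$ there are at most $C$ sparse families $\cS_i$ such that $|Hf|\le C\sum_iA_{\cS_i}|f|$ a.e.
\end{itemize}

We may assume that $w$ is locally integrable and not a.e.\ zero. Then $M_\Psi w\ge Mw\ge c_w/(1+|x|)$, so $H(f\one_{[-n,n]})\to Hf$ a.e.\ for $f\in L^1(M_\Psi w)$. By Fatou's lemma, sparse domination, homogeneity and monotone convergence, it suffices to prove
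$$
w\{A_\cS f>2\}\le C\int f\,M_\Psi w
$$
for $0\le f\in L^1$ and a finite sparse family $\cS$.

Step 1 below follows \cite{DLR}, where the resulting levels $k$ are then estimated separately. Our gain comes from letting all levels share one Orlicz average, in proportions $r_k$ with $\sum_k r_k\le1$. A telescoping argument of Bellman type shows that these proportions seldom increase by much.

\medskip\noindent\textbf{Step 1: levels.}
Fix an integer $k_0\ge1$ with $\sum_{k\ge k_0}2k^64^{-k}\le\frac12$. From now on $k\ge k_0$. By the Fefferman--Stein inequality, it suffices to estimate $w(\Omega)$, where
$$
\Omega=\{A_\cS f>2,\ Mf\le4^{-k_0}\}.
$$
Replace $w$ by $w\one_\Omega$. This does not increase $M_\Psi w$, and now $w(\mathbb R)=w(\Omega)<\infty$. Delete from $\cS$ all $Q$ with $w(Q)=0$ or $\langle f\rangle_Q=0$. We still have $A_\cS f>2$ $w$-a.e., and $\cS$ is the union over $k\ge k_0$ of the families
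$$
\cS_k=\{Q\in\cS:4^{-k-1}<\langle f\rangle_Q\le4^{-k}\}.
$$
For $\mathcal F\subset\cS$, let $\mathcal F^*$ be the set of its maximal intervals. Sparseness gives
\begin{equation}\label{pack}
\sum_{Q\in\mathcal F}|Q|\le2\sum_{Q\in\mathcal F^*}|Q| .
\end{equation}
In particular, for every interval $T$,
\begin{equation}\label{packf}
\sum_{Q\in\cS_k,\ Q\subset T}4^{-k}|Q|\le8\int_Tf .
\end{equation}

For $Q\in\cS$, let $Q^k$ be the set of points lying in at least $2^k$ members of $\cS$ strictly contained in $Q$. Then $|Q^k|\le2^{-2^k}|Q|$. Put $\nu_k(Q)=w(Q^k)$. A point belongs to $Q\setminus Q^k$ for at most $2^k$ intervals $Q\in\cS$, so
$$
A_\cS f\le1+\sum_k4^{-k}\sum_{Q\in\cS_k}\one_{Q^k}.
$$
Integrating against $w$ gives
\begin{equation}\label{start}
w(\Omega)\le\sum_k4^{-k}\sum_{Q\in\cS_k}\nu_k(Q).
\end{equation}

\medskip\noindent\textbf{Step 2: one average for all levels.}
For $Q\in\cS$ define
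$$
\nu(Q)=w(Q)+\sum_k\nu_k(Q),\qquad a(Q)=\frac{\nu(Q)}{|Q|},\qquad
r_k(Q)=\frac{\nu_k(Q)}{\nu(Q)} .
$$
Then $\sum_kr_k(Q)\le1$. Also $r_k(Q)\le\frac12$, because $\nu_k(Q)\le w(Q)$. We claim that
\begin{equation}\label{orlicz}
a(Q)\le C\,M_\Psi w\quad\text{on }Q.
\end{equation}
Indeed, suppose that $v=w/\mu$ satisfies $\int_Q\Psi(v)\le|Q|$, and let $t_k=2^{2^{k-1}}$. Then
$$
\int_{Q^k}v\le\frac{|Q|}{t_k}+\int_{Q\cap\{v>t_k\}}v .
$$
Since $1+\#\{k:t_k<s\}\le C\log\log(e^e+s)$, summing over $k$ gives $\nu(Q)/\mu\le C|Q|$. This proves \eqref{orlicz}.

Define \emph{stopping intervals} as follows. Start with $\cS^*$. If $T$ is a stopping interval, so are its \emph{children}, the maximal $Q\in\cS$ with $Q\subset T$ and $a(Q)>2a(T)$. Let $\pi Q$ be the smallest stopping interval containing $Q\in\cS$, so that $a(Q)\le2a(\pi Q)$. The values $a(T)$ grow geometrically along nested stopping intervals, so \eqref{orlicz} gives
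\begin{equation}\label{stop}
\sum_{T\text{ stopping}}a(T)\one_T\le C\,M_\Psi w .
\end{equation}

Call $Q\in\cS_k$, with $T=\pi Q$, \emph{good} if
$$
\nu_k(Q)\le2a(T)|Q|\,\big(r_k(T)+k^{-2}\big),
$$
and \emph{bad} otherwise. By \eqref{packf} and \eqref{stop}, the good intervals contribute to \eqref{start} at most
\begin{equation}\label{good}
16\sum_Ta(T)\sum_k\big(r_k(T)+k^{-2}\big)\int_Tf\le C\int f\,M_\Psi w .
\end{equation}

\medskip\noindent\textbf{Step 3: bad intervals.}
Fix $k$, and let $\cB_T$ be the family of bad $Q\in\cS_k$ with $\pi Q=T$. For $Q\in\cB_T$ we have $\nu_k(Q)\le\nu(Q)\le2a(T)|Q|$. Badness then implies
$$
r_k(Q)-r_k(T)>k^{-2}\qquad\text{and}\qquad 2a(T)|Q|<k^2\nu(Q).
$$
Together with \eqref{pack}, this yields
\begin{equation}\label{bad}
\sum_{Q\in\cB_T}\nu_k(Q)\le2\sum_{Q\in\cB_T^*}2a(T)|Q|\le2k^6D_T,
\end{equation}
where
$$
D_T=\sum_{Q\in\cB_T^*}\nu(Q)\big(r_k(Q)-r_k(T)\big)^2 .
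$$

We show that $\sum_TD_T\le w(\Omega)$. For $Q\in\cS$ put $V(Q)=\nu_k(Q)(1-r_k(Q))$, so that $0\le V(Q)\le w(Q)$. For every real $r$,
\begin{equation}\label{square}
V(Q)+\nu(Q)\big(r_k(Q)-r\big)^2=(1-2r)\nu_k(Q)+r^2\nu(Q).
\end{equation}
Let $Q_i\in\cS$ be disjoint subintervals of some $P\in\cS$. For every $l\ge k_0$, the sets $Q_i^l$ are disjoint subsets of $P^l$. Hence $\sum_i\nu_k(Q_i)\le\nu_k(P)$ and $\sum_i\nu(Q_i)\le\nu(P)$. Summing \eqref{square} with $r=r_k(P)\le\frac12$, we get
\begin{equation}\label{energy}
\sum_i\Big[V(Q_i)+\nu(Q_i)\big(r_k(Q_i)-r_k(P)\big)^2\Big]\le V(P).
\end{equation}

No member of $\cB_T^*$ is contained in a child of $T$. So each child of $T$ either lies in a member of $\cB_T^*$ or is disjoint from all of them. Apply \eqref{energy} with $P=T$ to the members of $\cB_T^*$ together with the children of the second kind. Then apply it in each $P\in\cB_T^*$ to the children of $T$ inside $P$, dropping the squares. The result is
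$$
D_T\le V(T)-\sum_{T'\text{ child of }T}V(T').
$$
The sum over $T$ telescopes, giving $\sum_TD_T\le\sum_{T\in\cS^*}V(T)\le w(\Omega)$.

By \eqref{bad}, the bad intervals therefore contribute at most
$$
\sum_k2k^64^{-k}w(\Omega)\le\tfrac12w(\Omega)
$$
to \eqref{start}. Absorbing this term and using \eqref{good}, we obtain $w(\Omega)\le C\int f\,M_\Psi w$. \qed

\begin{proof}[Proof of Corollary \ref{C}]
Necessity is Theorem \ref{A}. If $\liminf\Phi/\Psi>0$, then $\Psi\le L(1+\Phi)$ on $[0,\infty)$ for some $L\ge1$. By convexity of $\Psi$, this gives $M_\Psi w\le2L\,M_\Phi w$, and Theorem \ref{B} applies.
\end{proof}

\end{document}
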